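\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{section}

\newcommand{\bk}{\Bbbk}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Ver}{\mathtt{Ver}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tilt}{\operatorname{Tilt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
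\newcommand{\TAnn}{\operatorname{TAnn}}
\newcommand{\De}[1]{\Delta\langle #1\rangle}
\newcommand{\Le}[1]{L\langle #1\rangle}
\newcommand{\Te}[1]{T\langle #1\rangle}

\begin{document}

\title[Growth of decomposition numbers]{Decomposition numbers for three-row partitions grow subexponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in odd characteristic, an indecomposable tilting module for $SL_3$ with highest weight of size $n$ has dimension at most $n^{O(\log n)}$. The same bound follows for the decomposition numbers of $S_n$ labelled by partitions with at most three rows. This refutes the exponential growth predicted by Lusztig and Williamson. The proof combines a functor to the Verlinde category with a recursion through the Frobenius kernel.
\end{abstract}

\section*{Introduction}

Let $\bk$ be an algebraically closed field of characteristic $p>0$. The decomposition numbers $[S^\mu:D^\lambda]$ of the symmetric group $S_n$ are $0$ or $1$ when $\mu$ has two rows, see \cite{Jam}, and are unknown in general when $\mu$ has three rows. By \cite{Do,Er}, the three-row numbers are multiplicities of Weyl modules in the indecomposable tilting modules $T(\lambda)$ for $SL_3$. Donkin's tensor product formula reduces their computation to highest weights in two strips along the walls of the dominant chamber. Partial results on these strips were obtained in \cite{JeJ,Ra}.

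For $p>2$, Lusztig and Williamson \cite{LW} proposed a formula for the `second generation' of tilting characters in the strips, in terms of a dynamical system resembling billiards. Its most striking consequence is that the three-row decomposition numbers grow exponentially with the weight of the block. Further computations led L.T.~Jensen to correct the formula in \cite{JeL}. To our knowledge the order of growth has remained undecided, and all known upper bounds in the strips are exponential.

We show that the growth is not exponential. By Theorem~\ref{ThmMain}, there is an absolute constant $c$ such that, for every odd prime $p$ and every dominant weight $\lambda=a\omega_1+b\omega_2$ of $SL_3$,
$$\dim T(\lambda)\;\le\;(n+2)^{c\log_p(n+p)},\qquad\mbox{where }n=a+b.$$
The same bound holds for the total dimension of the minimal tilting complex of the simple module $L(\lambda)$, and for $[S^\mu:D^\nu]$ whenever $\mu\vdash n$ has at most three rows. We do not decide whether the corrected formula of \cite{JeL} holds, but any valid formula must respect this bound. We do not treat $p=2$, or more than three rows.

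Our first step is related to an idea of Coulembier \cite{Co1,Co2}. Every object $X$ of a symmetric tensor category determines a T-prime ideal $\TAnn(X)<\bk S_\infty$, and with it an inductive system of simple modules, whose size can be studied in the tensor category. One example is the object $\unit\oplus\sL_2$ of the Verlinde category $\Ver_p$. Its inductive system singles out precisely the two strips. The corresponding functor to $\Ver_p$ turns out to kill the differentials of minimal tilting complexes in singular blocks. This bounds the \emph{number} of terms from the strips in such a complex by a polynomial.

To bound their \emph{size}, we realise each of these terms at the end of a tilting coresolution of a Weyl module. Splicing the coresolution with its dual removes that term. What remains is projective over the Frobenius kernel $G_1$ and has small cohomology. Passing to $G/G_1$ then divides all weights by $p$, whereas the choice of Weyl module has at most doubled them, so we can iterate.

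Several ingredients have precedents. Restriction to a Levi subalgebra is the source of the prime tensor ideals of quantum tilting modules in \cite{CEO}. Lemma~\ref{LemWindow} is close in spirit to Rasmussen's results on the second cell \cite{Ra}. The splice is a finite version of a Tate resolution. Treating the strata of the nilpotent cone one at a time was suggested to us by work of Achar and Hardesty \cite{AH}, although we use none of their results.

Section~\ref{SecPrel} contains background and some estimates for complexes. In Section~\ref{SecCount} we count terms using $\Ver_p$, and in Section~\ref{SecRes} we construct and splice the coresolutions. The main theorem is proved in Section~\ref{SecMain} and applied to symmetric groups in Section~\ref{SecSym}.

\section{Preliminaries}\label{SecPrel}

From now on $p>2$ and $G=SL_3$, with natural module $V$. Modules are finite dimensional. Our reference for standard facts is \cite{Ja}.

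\subsection{Weights and blocks}

\subsubsection{} We write $(a,b)$ for $a\omega_1+b\omega_2$. Thus $\rho=(1,1)$, and the simple roots are $\alpha_1=(2,-1)$ and $\alpha_2=(-1,2)$. The norm
$$|(a,b)|:=\max\{|a|,|b|,|a+b|\}$$
is invariant under the Weyl group $W$. For dominant weights, $\mu<\lambda$ implies $|\mu|\le|\lambda|-1$.

We denote the simple, Weyl, dual Weyl and indecomposable tilting modules by $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$. We have $\dim\Delta(\lambda)\le(|\lambda|+1)^3$. For real $n\ge0$, let $\Rep_n$ be the category of $G$-modules all of whose weights have norm at most $n$.

In statements involving a parameter $n\geq 0$, we write $f\lesssim g$ if $f\le(n+p)^Cg$ for an absolute constant $C$. In particular, $C$ does not depend on $p$.

\subsubsection{} For $x=\lambda+\rho$ we set $\De{x}:=\Delta(\lambda)$, and similarly for $\Le{x}$ and $\Te{x}$. The affine Weyl group $W_p$ is generated by the reflections in the lines on which one of $s$, $t$, $s+t$ is a fixed multiple of $p$. A weight $x=(s,t)$ lies on none, one or three of these lines. We call it {\bf regular}, an {\bf edge point} or a {\bf vertex} accordingly. The {\bf block} of $x$ is the category of modules with composition factors $\Le{x'}$ for $x'\in W_px$. By the linkage principle, $\Rep G$ is the direct sum of its blocks.

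\subsubsection{}\label{Transl} Let $x,y$ lie in one closed alcove and let $\nu$ be the dominant $W$-conjugate of $y-x$. Translation from the block of $x$ to that of $y$ is given by tensoring with $L(\nu)$ and projecting. It is exact, and biadjoint to translation in the opposite direction. We only use it for $\nu=r\omega_i$ with $0<r<p$, in which case $L(\nu)$ is a tilting module of dimension at most $p^2$. The following facts are in \cite[II.7.8, II.7.13, II.7.15]{Ja}.
\begin{enumerate}
\item For $w\in W_p$, the Weyl character of $wx$ is sent to the sum of the Weyl characters of the distinct points $wuy$, with $u\in\mathrm{Stab}_{W_p}(x)$.
\item The translate of $\De{x}$ has a Weyl filtration with one factor for each strictly dominant point in $\mathrm{Stab}_{W_p}(x)y$.
\item If $x$ is an edge point and $y$ is an endpoint of its edge, then $\Le{x}$ is sent to $\Le{y}$ if $y-x$ is dominant, and to zero otherwise.
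\end{enumerate}

\subsection{Minimal tilting complexes}

\subsubsection{} The functor $K^b(\Tilt G)\to D^b(\Rep G)$ is an equivalence. A complex of tilting modules is {\bf minimal} if its differentials are radical, meaning that no component between indecomposable summands is invertible. Every $Y\in D^b(\Rep G)$ is represented by a bounded minimal complex $C(Y)$, unique up to isomorphism. Any bounded tilting complex representing $Y$ is the direct sum of $C(Y)$ and complexes of the form $T\xrightarrow{1}T$. We refer to \cite{Gr} for details. We set
$$\|Y\|:=\sum_i\dim C(Y)^i,\qquad h(Y):=\sum_i\dim H^i(Y),\qquad \sigma(n):=\max_{|\lambda|\le n}\|L(\lambda)\|.$$

\begin{lemma}\label{LemBasic}
\begin{enumerate}
\item For $M\in\Rep_n$, the complex $C(M)$ has terms in $\Rep_n$ and lies in degrees $[-n,n]$. If $M$ has a Weyl filtration, it lies in degrees $[0,n]$.
\item The function $\|\cdot\|$ is invariant under shifts and subadditive on distinguished triangles. If the cohomology of $Y$ is in $\Rep_n$, then $\|Y\|\le h(Y)\sigma(n)$.
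\item We have $h(Y)\le\|Y\|$ and $\dim T(\lambda)\le\|L(\lambda)\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The minimal complex of a cone is a summand of the cone of the minimal complexes, which gives (2). Part (1) then follows by induction on $n$. Indeed, the kernel of $\Delta(\lambda)\to L(\lambda)$ and the cokernel of $\Delta(\lambda)\to T(\lambda)$ are in $\Rep_{|\lambda|-1}$, and the latter has a Weyl filtration. For (3), comparing characters shows that $T(\lambda)$ occurs in $C(L(\lambda))$.
\end{proof}

The next lemma limits the cancellation in a complex which is only partly minimal.

\begin{lemma}\label{LemCancel}
Let $K$ be a bounded complex of modules with $K^i=A^i\oplus B^i$. Assume that each $A^i$ is tilting and that the components $A^i\to A^{i+1}$ of the differential are radical. Then
$$\sum_i\dim A^i\;\le\;\|K\|+5\sum_i\|B^i\|.$$
\end{lemma}
\begin{proof}
For a dominant $\nu$, consider the additive functor on $\Tilt G$ given by $\Hom(T(\nu),-)$ modulo radical morphisms. Applying it termwise and taking cohomology defines a cohomological functor $H_\nu^\ast$ on $D^b(\Rep G)$. The dimension of $H^j_\nu(Y)$ is the multiplicity of $T(\nu)$ in $C(Y)^j$.

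The stupid filtration of $K$ gives a spectral sequence $E_1^{ij}=H^j_\nu(K^i)\Rightarrow H_\nu^{i+j}(K)$. Write $E_1=E_A\oplus E_B$ according to the decomposition of the $K^i$. The summand $E_A$ lies in row $j=0$, and the component $E_A\to E_A$ of $d_1$ vanishes. So $d_1$ has rank at most $2\dim E_B$. Every later differential has its source or target outside row $0$, so their ranks add up to at most $\dim E_B$. Hence $\dim E_\infty\ge\dim E_A-5\dim E_B$. Now multiply by $\dim T(\nu)$ and sum over $\nu$.
\end{proof}

\subsection{The Frobenius kernel}

\subsubsection{} Let $G_1$ be the Frobenius kernel and write $M^{[1]}$ for the Frobenius twist. Let $\cI$ be the class of tilting modules that are projective, or equivalently injective, over $G_1$. It is closed under taking summands and tensoring with tilting modules. By \cite[II.E.8]{Ja}, we have $\Te{s,t}\in\cI$ if and only if $s,t\ge p$.

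Every indecomposable module in $\cI$ is of the form
\begin{equation}\label{eqDonkin}
Q(\mu)\otimes T(\nu)^{[1]},
\end{equation}
where $\mu$ is $p$-restricted and $Q(\mu)$ is a tilting module which restricts to the $G_1$-injective hull of $L(\mu)$. Conversely, these modules are all indecomposable and in $\cI$. This is Donkin's formula, see \cite{Do} and \cite[II.E.9]{Ja}. Its validity for $SL_3$ with $p=3$ is included in \cite{BNPS}. The Steinberg module $St$ is among the $Q(\mu)$.

\subsubsection{} Let $\mathbb{L}$ be the direct sum of the $L(\mu)$ with $\mu$ $p$-restricted. We define a left exact endofunctor of $\Rep G$ by
$$\Gamma M:=\Hom_{G_1}(\mathbb{L},M)^{[-1]},$$
and set $R^j\Gamma M:=\Ext^j_{G_1}(\mathbb{L},M)^{[-1]}$, which is zero for $j<0$. To complexes we always apply $\Gamma$ \emph{termwise}.

\begin{lemma}\label{LemGamma}
\begin{enumerate}
\item The functor $\Gamma$ sends $\Rep_n$ to $\Rep_{n/p}$, and $\dim M\le p^8\dim\Gamma M$.
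\item It sends modules in $\cI$ to tilting modules, and radical morphisms between them to radical morphisms.
\item For $j\ge0$ we have $\dim R^j\Gamma M\le p^5(j+1)^7\dim M$.
\item For a bounded complex $K$ of modules,
$$\dim H^j(\Gamma K)\;\le\;\sum_i\dim R^{j-i}\Gamma(H^iK)+\sum_{l\ge1}\dim R^l\Gamma(K^{j-l-1}).$$
\end{enumerate}
\end{lemma}
\begin{proof}
The $G_1$-socle of $M$ is $\bigoplus_\mu L(\mu)\otimes\Hom_{G_1}(L(\mu),M)$, and indecomposable injective $G_1$-modules have dimension at most $p^8$. This gives (1).

The functor $\Gamma$ sends \eqref{eqDonkin} to $T(\nu)$. If a morphism between two such modules becomes invertible, then they have the same $\mu$ and $\nu$, and the morphism is injective on the $G_1$-socle. It is then an isomorphism, which proves (2).

The May spectral sequence \cite[I.9]{Ja} bounds the Poincar\'e series of $H^\ast(G_1,N)$ coefficientwise by $\dim N\cdot(1+u)^8/(1-u^2)^8=\dim N/(1-u)^8$. Since $\dim\mathbb{L}\le p^5$, we get (3).

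For (4), the first sum bounds the dimension of $\Ext^j_{G_1}(\mathbb{L},K)$. In the spectral sequence $E_1^{il}=R^l\Gamma(K^i)\Rightarrow\Ext^{i+l}_{G_1}(\mathbb{L},K)$ we have $E_2^{j0}=H^j(\Gamma K)$. No later differential leaves this term, and those entering it come from subquotients of the terms in the second sum.
\end{proof}

\section{Counting in the Verlinde category}\label{SecCount}

\subsection{A functor to $\Ver_p$}

\subsubsection{} The Verlinde category $\Ver_p$ is the semisimplification of $\Tilt SL_2$, see for instance \cite{Os}. We denote the quotient functor by $T\mapsto\overline{T}$. It sends the indecomposable tilting module of highest weight $m$ to a simple object $\sL_{m+1}$ if $m\le p-2$, and to zero otherwise. Set
$$q:=e^{\pi\sqrt{-1}/p}\qquad\mbox{and}\qquad[j]:=\frac{q^j-q^{-j}}{q-q^{-1}}.$$
The character of that tilting module takes at $q$ the value $[m+1]>0$ if $m\le p-2$. Otherwise it takes the value $0$, since it is divisible by the Steinberg character.

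\begin{lemma}\label{LemSL2}
If a bounded complex $K$ of tilting $SL_2$-modules represents a module $M$, then the cohomology of $\overline{K}$ has total length at most $\dim M$.
\end{lemma}
\begin{proof}
In this proof all modules are for $SL_2$. The length in question defines a function $\ell$ on $D^b(\Rep SL_2)$ which is subadditive on triangles. Let $B$ be a Borel subgroup. Then $M=R\Ind_B^{SL_2}M$ is an iterated extension of $\dim M$ objects induced from characters. Each of these is zero, a dual Weyl module, or a shifted Weyl module. It thus suffices to show $\ell(\Delta(m))\le1$, the case of $\nabla(m)$ being dual.

This is clear for $m\le p-2$. Otherwise write $m=m_0+i$, with $m_0=p-1+pj$ and $0\le i<p$. The module $\Delta(m_0)=St\otimes\Delta(j)^{[1]}$ is represented by a complex of tilting modules which vanish in $\Ver_p$. The same then holds for every summand of $\Delta(m_0)\otimes\Delta(i)$, since $\Delta(i)$ is tilting. If $i=0$ we are done. If $i>0$, one such summand is an extension of $\Delta(m)$ and $\Delta(m-2i)$. So $\ell(\Delta(m))=\ell(\Delta(m-2i))$, and we conclude by induction.
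\end{proof}

\subsubsection{} Consider the subgroup $SL_2<G$ with root $\alpha_2$. It commutes with the torus of matrices $\mathrm{diag}(z^2,z^{-1},z^{-1})$, which grades every $G$-module. The weight $(a,b)$ has degree $2a+b$. Tilting modules restrict to tilting $SL_2$-modules, see \cite{Do}, so we obtain a symmetric monoidal functor
$$F:\Tilt G\to\{\mbox{graded objects of }\Ver_p\},\qquad F(T)=\bigoplus_{d\in\mZ}\overline{T_d}.$$
It vanishes on $\cI$, and $F(V)=\unit\oplus\sL_2$, with summands in degrees $2$ and $-1$.

Let $\chi(M)\in\mR[z^{\pm1}]$ be the character of $M$ evaluated at $\mathrm{diag}(z^2,qz^{-1},q^{-1}z^{-1})$. For $T$ tilting, the coefficient of $z^d$ in $\chi(T)$ is non-negative, and positive if and only if $F(T)_d\ne0$. We call the set of these $d$ the {\bf support} of $T$.

\begin{remark}\label{RemTprime}
Suppose $b\le p-2$. The top degree component of $T(a,b)$, in degree $2a+b$, has highest $SL_2$-weight $b$, with multiplicity one. So $\sL_{b+1}$ occurs exactly once in $F(T(a,b))_{2a+b}$. Dually, if $a\le p-2$, then $\sL_{a+1}$ occurs exactly once in the bottom degree $-a-2b$. Hence $F(T)=0$ if and only if $T\in\cI$.

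In the language of \cite{Co1}, an idempotent $e\in\bk S_n$ therefore lies in the T-prime ideal $\TAnn(\unit\oplus\sL_2)$ if and only if $eV^{\otimes n}\in\cI$. So the inductive system of this ideal corresponds to the summands of the $V^{\otimes n}$ in the two strips. The map $\chi$ is a graded version of the Frobenius--Perron dimension on $\Ver_p$.
\end{remark}

\subsection{Singular blocks} Fix the block of an edge point.

\begin{lemma}\label{LemWindow}
The indecomposable tilting modules in the block which are not in $\cI$ have pairwise disjoint supports.
\end{lemma}
\begin{proof}
By Weyl's character formula,
\begin{equation}\label{eqWeyl}
(z^3-[2]+z^{-3})\,\chi(\De{s,t})\;=\;[t]\,z^{2s+t}-[s+t]\,z^{t-s}+[s]\,z^{-s-2t}.
\end{equation}
The differences of the three exponents are $3s$, $3t$ and $3(s+t)$. The group $W$ permutes the exponents, and translations in $W_p$ change them by multiples of $3p$. So their residues modulo $3p$ form a multiset $\{d,d,d'\}$, with $d\ne d'$, which depends only on the block. The term with residue $d'$ has coefficient zero.

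For every $M$ in the block, $(z^3-[2]+z^{-3})\chi(M)$ thus lies in $z^d\,\mR[z^{\pm3p}]$. It vanishes when $z^3=q$, so it is divisible by
$$1+z^{3p}\;=\;(z^3-[2]+z^{-3})\sum_{j=1}^{p-1}[j]\,z^{3j}.$$
It follows that the support of a tilting module in the block is a union of the pairwise disjoint sets
$$\{d+3pi+3j\mid 0<j<p\},\qquad i\in\mZ,$$
which we call windows. A window has diameter $3p-6$, while a set containing two windows has diameter at least $6p-6$.

We claim that, for \emph{every} edge point $(s,t)$ with $0<t<p$ and $s>0$, the support of $\Te{s,t}$ is a single window for its own block. It is non-empty by Remark~\ref{RemTprime}. Fix $t$. The possible values of $s$ are the positive integers congruent to $0$ or $-t$ modulo $p$. For the first one, $s=p-t$, all degrees in $\Te{s,t}$ lie in an interval of length $3p-6$, so the claim holds. Consecutive values $s<s+r$ satisfy $r\le p-1$. The module $\Te{s+r,t}$ is a summand of $\Te{s,t}\otimes T(r\omega_1)$, and the support of $T(r\omega_1)$ lies in $[-r,2r]$. By induction, the support of $\Te{s+r,t}$ has diameter at most $(3p-6)+3(p-1)<6p-6$. This proves the claim. By duality it also holds when $0<s<p$.

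It remains to show that distinct modules in our block have distinct windows. By Remark~\ref{RemTprime}, the largest element of the window of $\Te{s,t}$ is
$$2s+t-3\quad\mbox{if }t<p,\qquad\qquad 3p-s-2t-3\quad\mbox{if }s<p.$$
Suppose that $\Te{s,t}$ and $\Te{s',t'}$ have the same window. If $t,t'<p$, then $t\equiv t'$ modulo $2$. Moreover, both $3t$ and $3t'$ are congruent to $\pm(d-d')$ modulo $3p$, so $t'\in\{t,p-t\}$. As $p$ is odd, we get $t'=t$ and then $s'=s$. The case $s,s'<p$ is dual. In the remaining case we may assume $t<p\le s$ and $s'<p\le t'$. Then $2s+t>2p>3p-s'-2t'$, a contradiction.
\end{proof}

\begin{prop}\label{PropCount}
For a module $M$ in the block, the terms of $C(M)$ have in total at most $\dim M$ indecomposable summands outside $\cI$.
\end{prop}
\begin{proof}
All terms of $C(M)$ lie in the block. Let $T\notin\cI$ be an indecomposable tilting module in the block. By Remark~\ref{RemTprime}, there are $d\in\mZ$ and a simple object $\sL$ which occurs exactly once in $F(T)_d$. By Lemma~\ref{LemWindow}, no other indecomposable summand of $C(M)$ contributes to degree $d$.

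The $\sL$-isotypic part of the complex $F(C(M))_d$ therefore has one copy of $\sL$ for each occurrence of $T$ in $C(M)$. By minimality, the components of its differentials are induced by nilpotent endomorphisms of $T$, so they vanish. Different $T$ give different $d$. Hence the number of summands outside $\cI$ is at most the length of the cohomology of $F(C(M))$. This is at most $\dim M$ by Lemma~\ref{LemSL2}.
\end{proof}

\section{Coresolutions of Weyl modules}\label{SecRes}

\subsection{Translation along a wall}

\subsubsection{} Fix $0<s<p$. The edge points $(s,t)$ with $t\ge p$ are, in increasing order,
$$x_{2j}=(s,(j+1)p),\qquad x_{2j+1}=(s,(j+2)p-s),\qquad j\ge0.$$
Set $r_a=s$ for even $a$ and $r_a=p-s$ for odd $a$, so that $x_a=x_{a-1}+r_a\omega_2$. We also define
$$v_a:=(ap,p)\qquad\mbox{and}\qquad y_a:=v_a+r_a\omega_1.$$
Then $y_0=x_0$ and $y_{a-1}=v_a-r_a\omega_1$. We have $y_{2j}=x_{2j}+jp\alpha_1$, and $y_{2j+1}$ is the reflection of $x_{2j+1}$ in the line with first coordinate $(j+1)p$. So $y_a\in W_px_a$. In both cases
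\begin{equation}\label{eqDouble}
|y_a|\;=\;2|x_a|-p-s.
\end{equation}

For $a\ge1$, the points $y_{a-1}$ and $y_{a-1}+r_a\omega_2$ lie in a closed alcove with vertex $v_a$, and the second is the reflection of $y_a$ in a line through $v_a$. Let $\tau_a$ be the corresponding translation functor from the block of $y_{a-1}$ to that of $y_a$. It is given by tensoring with $T(r_a\omega_2)$ and projecting. Let $Q_a$ be the translate of $\De{v_a}$ to the block of $y_a$.

\begin{lemma}\label{LemSES}
For $a\ge1$ there is a short exact sequence
$$0\to\De{y_a}\to Q_a\to\tau_a\De{y_{a-1}}\to0.$$
\end{lemma}
\begin{proof}
Abbreviate $v=v_a$, $r=r_a$ and $M=\tau_a\De{y_{a-1}}$. Set
$$u_+=v+r(\omega_2-\omega_1)\qquad\mbox{and}\qquad u_-=v-r\omega_2,$$
so that $y_a>u_+>u_-$. By \ref{Transl}(2), the Weyl factors of $M$ are $\De{u_\pm}$, and those of $Q_a$ are $\De{y_a}$ and $\De{u_\pm}$. Let $\theta$ and $\theta'$ be the translation functors to the block of $v$ from the blocks of $y_a$ and $y_{a-1}$. By \ref{Transl}(3),
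$$\theta\Le{u_+}=0,\qquad\theta\Le{u_-}=\Le{v},\qquad\theta'\Le{y_{a-1}}=\Le{v}.$$

Let $\tau_a^\ast$ be the adjoint of $\tau_a$. The stabiliser of $u_+$ has order two and fixes $v$, but not $y_{a-1}$. So \ref{Transl}(1) gives $\theta'\tau_a^\ast=2\theta$ on characters. Thus $\theta'\tau_a^\ast\Le{u_+}=0$, which means that $\Le{y_{a-1}}$ is not a composition factor of $\tau_a^\ast\Le{u_+}$. By adjunction $\Hom(M,\Le{u_+})=0$, so $M$ has simple top $\Le{u_-}$.

The module $\theta M$ is filtered by two copies of $\De{v}$, and hence is their direct sum. It surjects onto $\theta\Le{u_-}=\Le{v}$. So there is a morphism $\De{v}\to\theta M$ whose composite with this surjection is non-zero. The adjoint morphism $Q_a\to M$ is non-zero on the top of $M$, and therefore surjective. It kills the submodule $\De{y_a}\subset Q_a$, whose highest weight does not occur in $M$. Comparing dimensions concludes the proof.
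\end{proof}

\begin{prop}\label{PropRes}
Assume that $\lambda+\rho$ is an edge point and $T(\lambda)\notin\cI$. There are a dominant $\mu$ with $|\mu|\le2|\lambda|$, and $a\ge0$, such that $C(\Delta(\mu))$ is of the form
$$C^0\to C^1\to\cdots\to C^{a-1}\to C^a,$$
with $C^i\in\cI$ for $i<a$ and with $T(\lambda)$ a summand of $C^a$.
\end{prop}
\begin{proof}
The strictly dominant edge points of norm less than $2p$ all lie in the closed alcove with vertices $(p,0)$, $(0,p)$ and $(p,p)$. No two of them are $W_p$-conjugate, so their Weyl modules are tilting. For these we take $\mu=\lambda$ and $a=0$.

Otherwise, after applying the diagram automorphism if necessary, we have $\lambda+\rho=x_a$ for some $s$ and $a$. We take $\mu=y_a-\rho$, so that $|\mu|\le2|\lambda|$ by \eqref{eqDouble}. Since $\De{x_0}$ is tilting, so is
$$U_a:=\tau_a\cdots\tau_1\De{x_0}.$$
As $\Te{x_a}$ is a summand of $T(r_a\omega_2)\otimes\Te{x_{a-1}}$, it is a summand of $U_a$, by induction.

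We claim that $\De{y_a}$ is represented by a tilting complex $K_a$ in degrees $[0,a]$, with $K_a^a=U_a$ and all other terms in $\cI$. This is clear for $a=0$. For $a\ge1$ we have
$$\De{v_a}\;\simeq\;St\otimes\Delta((a-1)\omega_1)^{[1]},$$
see \cite[II.3.19]{Ja}. By Lemma~\ref{LemBasic}(1) and \eqref{eqDonkin}, this module is represented by a complex with terms in $\cI$ in degrees $[0,a-1]$. Hence the same is true for $Q_a$. By Lemma~\ref{LemSES}, we can take for $K_a$ the cone of a morphism $C(Q_a)\to\tau_aK_{a-1}$, shifted by $[-1]$. This proves the claim.

In passing from $K_a$ to its minimal complex, no summand outside $\cI$ can cancel, since all of them are in the same degree.
\end{proof}

\begin{example}
For $p=3$ and $s=a=1$, the coresolution is
$$0\to\Delta(4,2)\to T(4,2)\to T(0,4)\to0,$$
with terms of dimensions $60$, $81$ and $21$.
\end{example}

\subsection{Splicing}

\begin{prop}\label{PropSplice}
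Assume that $\lambda+\rho$ is an edge point, that $|\lambda|\le n$ and that $T(\lambda)\notin\cI$. Then
\begin{enumerate}
\item $\dim R^l\Gamma\, T(\lambda)\lesssim1$, for $1\le l\le2n$;
\item $\|\Gamma\, T(\lambda)\|\lesssim\sigma(2n/p)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\mu$, $a$ and $C=C(\Delta(\mu))$ as in Proposition~\ref{PropRes}. By Lemma~\ref{LemBasic}(1), we have $a\le2n$ and $C^i\in\Rep_{2n}$. It suffices to prove both estimates with $C^a$ in place of its summand $T(\lambda)$.

The $C^i$ with $i<a$ are injective over $G_1$. So for $l\ge1$, the space $R^l\Gamma C^a$ has the same dimension as $R^{l+a}\Gamma\Delta(\mu)$. Now (1) follows from Lemma~\ref{LemGamma}(3).

For (2), we first show that
\begin{equation}\label{eqSplice}
\sum_{i<a}\dim\Gamma C^i\;\lesssim\;\sigma(2n/p).
\end{equation}
We can assume $a\ge1$. The contravariant duality on $\Rep G$ fixes tilting modules and exchanges $\Delta(\mu)$ with $\nabla(\mu)$. It turns $C$ into an exact sequence
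$$0\to C^a\to C^{a-1}\to\cdots\to C^0\to\nabla(\mu)\to0.$$
Splicing the two sequences along $C^a$ gives a complex
$$X:\qquad C^0\to\cdots\to C^{a-1}\to C^{a-1}\to\cdots\to C^0$$
in degrees $[0,2a-1]$. Its only cohomology is $\Delta(\mu)$ in degree $0$ and $\nabla(\mu)$ in degree $2a-1$. It is minimal, because the middle differential factors through the radical morphism $C^{a-1}\to C^a$. Its terms are in $\cI$.

By Lemma~\ref{LemGamma}(1) and (2), $\Gamma X$ is a minimal tilting complex with terms in $\Rep_{2n/p}$. By Lemma~\ref{LemGamma}(3) and (4), we have $h(\Gamma X)\lesssim1$; here the second sum in (4) vanishes and only degrees $0\le j<2a$ occur. Lemma~\ref{LemBasic}(2) now gives
$$2\sum_{i<a}\dim\Gamma C^i\;=\;\|\Gamma X\|\;\le\;h(\Gamma X)\,\sigma(2n/p),$$
which proves \eqref{eqSplice}.

Next consider the complex $\Gamma C$, in degrees $[0,a]$. For $j\le a$, the second sum in Lemma~\ref{LemGamma}(4) vanishes again. So $h(\Gamma C)\lesssim1$, and $\|\Gamma C\|\lesssim\sigma(2n/p)$. Finally, $(\Gamma C^a)[-a]$ is a subcomplex of $\Gamma C$, and the quotient has the tilting terms $\Gamma C^i$ with $i<a$. Therefore
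$$\|\Gamma C^a\|\;\le\;\|\Gamma C\|+\sum_{i<a}\dim\Gamma C^i\;\lesssim\;\sigma(2n/p).\qedhere$$
\end{proof}

\section{The growth of tilting modules}\label{SecMain}

Let $\sigma_0(n)$ be the maximum of $\|L(\lambda)\|$ over the $\lambda$ with $|\lambda|\le n$ for which $\lambda+\rho$ is not regular. We set $\sigma_0(n)=0$ if there are none.

\subsection{Two estimates}

\begin{prop}\label{PropSing}
We have $\sigma_0(n)\lesssim\sigma(2n/p)$.
\end{prop}
\begin{proof}
Let $L=L(\lambda)$, with $|\lambda|\le n$ and $\lambda+\rho$ not regular. The complex $C=C(L)$ lies in degrees $[-n,n]$ and has terms in $\Rep_n$. Write $C^i=P^i\oplus N^i$, where $P^i\in\cI$ and $N^i$ has no non-zero summand in $\cI$.

If $\lambda+\rho$ is a vertex, then all $N^i$ are zero. If it is an edge point, Proposition~\ref{PropCount} shows that the $N^i$ have at most $(n+1)^3$ indecomposable summands in total. So Proposition~\ref{PropSplice} gives
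$$\sum_i\|\Gamma N^i\|\lesssim\sigma(2n/p)\qquad\mbox{and}\qquad\sum_i\sum_{l=1}^{\lfloor 2n\rfloor}\dim R^l\Gamma N^i\lesssim1.$$
By the second estimate and Lemma~\ref{LemGamma}(3) and (4), we have $h(\Gamma C)\lesssim1$. The terms of $\Gamma C$ are in $\Rep_{n/p}$, so $\|\Gamma C\|\lesssim\sigma(n/p)$.

By Lemma~\ref{LemGamma}(2), we can apply Lemma~\ref{LemCancel} to $\Gamma C$, with $A^i=\Gamma P^i$ and $B^i=\Gamma N^i$. Using also Lemma~\ref{LemGamma}(1) and Lemma~\ref{LemBasic}(3), we find
$$\|L\|\;\le\;p^8\sum_i\dim\Gamma C^i\;\le\;p^8\Big(\|\Gamma C\|+6\sum_i\|\Gamma N^i\|\Big)\;\lesssim\;\sigma(2n/p).\qedhere$$
\end{proof}

\begin{prop}\label{PropReg}
We have $\sigma(n)\lesssim\sigma_0(n+p)$.
\end{prop}
\begin{proof}
Let $B<G$ be the negative Borel subgroup. For an arbitrary weight $x$, set $\cH(x):=R\Ind_B^G(x-\rho)$. A simple module $L\in\Rep_n$ satisfies $L=R\Ind_B^GL$. It is thus an iterated extension of $\dim L\le(n+1)^3$ objects $\cH(x)$ with $|x|\le n+2$, and it suffices to bound these.

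First let $y$ be a non-regular weight with $|y|\le n+p+2$. By the strong linkage principle \cite[II.6.13]{Ja}, the cohomology of $\cH(y)$ lies in the block of $y$ and in $\Rep_{n+p}$. The variety $G/B$ is a divisor of bidegree $(1,1)$ in $\mathbb{P}^2\times\mathbb{P}^2$. So $h(\cH(y))$ is bounded by the total cohomology of two line bundles on $\mathbb{P}^2\times\mathbb{P}^2$ with degrees $O(n+p)$. Hence $h(\cH(y))\lesssim1$, and
\begin{equation}\label{eqLine}
\|\cH(y)\|\;\lesssim\;\sigma_0(n+p).
\end{equation}

Now let $x$ be regular with $|x|\le n+2$. Choose a minimal gallery from the alcove of $x$ to the fundamental alcove, and let $x=x^0,x^1,\dots,x^m$ be the $W_p$-conjugates of $x$ in its alcoves. The gallery crosses only the lines separating its ends, each once. So $m\lesssim1$, and all points in its closed alcoves have norm at most $n+p+2$.

On the edge between $x^i$ and $x^{i+1}$ we can choose an edge point $y$ such that $x^i-y$ is $W$-conjugate to $r\omega_1$ or $r\omega_2$, with $0<r<p$. Indeed, for $(s,t)$ in the fundamental alcove one takes $(0,t)$, $(s,0)$ or $(p-t,t)$. Let $\theta$ be translation from the block of $y$ to that of $x$, and let $L(\nu)$ be the tilting module defining it.

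By the tensor identity, $L(\nu)\otimes\cH(y)$ is an iterated extension of the $\cH(y+\eta)$, for $\eta$ running over the weights of $L(\nu)$. The only $y+\eta$ in $W_px$ are $x^i$ and $x^{i+1}$, once each, see \cite[II.7.7, II.7.12]{Ja}. So $\theta\cH(y)$ is an extension of $\cH(x^i)$ and $\cH(x^{i+1})$, in one of the two orders, and
$$\|\cH(x^i)\|\;\le\;\|\cH(x^{i+1})\|+p^2\,\|\cH(y)\|.$$
Finally, $\cH(x^m)$ is a tilting module of dimension at most $p^3$. The result follows from \eqref{eqLine}.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{ThmMain}
There is an absolute constant $c$ such that, for every prime $p>2$ and every dominant weight $\lambda$ of $SL_3$ with $|\lambda|\le n$,
$$\dim T(\lambda)\;\le\;\|L(\lambda)\|\;\le\;(n+2)^{c\log_p(n+p)}.$$
\end{theorem}
\begin{proof}
The first inequality is Lemma~\ref{LemBasic}(3). If $n\le p-2$, then $L(\lambda)$ is tilting and $\sigma(n)\le(n+1)^3$. This also shows that $\sigma(7)$ is bounded independently of $p$, since only $p=3,5,7$ are not covered. We can now assume that $n$ is an integer with $n\ge p-1$.

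By Propositions~\ref{PropSing} and~\ref{PropReg}, there is an absolute constant $c_1$ such that
$$\sigma(m)\;\le\;(m+p)^{c_1}\,\sigma(2m/p+2),\qquad\mbox{for all }m\ge0.$$
Set $n_0=n$ and $n_{j+1}=2n_j/p+2$. Since $p\ge3$, we have $n_j\le(2/p)^jn+6$ and $p/2\ge p^{1/3}$. So $n_j\le7$ for $j=\lceil3\log_pn\rceil$, and
$$\sigma(n)\;\le\;\sigma(7)\,(n+p+6)^{c_1(3\log_pn+1)}.$$
The theorem follows, since $n+p+6\le(n+2)^2$ and $\log_p(n+p)\ge1$.
\end{proof}

\begin{remark}
In the range $|\lambda|\le p^r$, the bound is a polynomial in $|\lambda|$ whose degree is $O(r)$, independently of $p$. For $p=2$, the factor $2$ in \eqref{eqDouble} exactly offsets the Frobenius twist, and the recursion no longer contracts.
\end{remark}

\section{Symmetric groups}\label{SecSym}

Let $c$ be as in Theorem~\ref{ThmMain}, and set $\beta_p(n):=(n+2)^{c\log_p(n+p)}$.

\subsection{Decomposition numbers}

For $\mu\vdash n$, we denote the Specht module by $S^\mu$ and the Young permutation module by $M^\mu$.

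\begin{theorem}\label{ThmSym}
Let $p>2$. For every $\mu\vdash n$ with at most three rows, and every simple $\bk S_n$-module $D$,
$$[S^\mu:D]\;\le\;[M^\mu:D]\;\le\;[V^{\otimes n}:D]\;\le\;\beta_p(n).$$
Moreover, the $\bk S_n$-module $V^{\otimes n}$ has length at most $(n+1)^2\beta_p(n)$.
\end{theorem}
\begin{proof}
The first two inequalities hold because $S^\mu\subset M^\mu$ and $M^\mu$ is a weight space of $V^{\otimes n}$. If $e\in\bk S_n$ is a primitive idempotent for $D$, then $[V^{\otimes n}:D]=\dim eV^{\otimes n}$.

By \cite{DP}, the algebra morphism $\bk S_n\to\End_{GL_3}(V^{\otimes n})=\End_G(V^{\otimes n})$ is surjective. So $eV^{\otimes n}$ is either zero or an indecomposable summand $T(\lambda)$ of $V^{\otimes n}$, and distinct $D$ give distinct $\lambda$. These weights satisfy $|\lambda|\le n$, so there are at most $(n+1)^2$ of them. Now apply Theorem~\ref{ThmMain}.
\end{proof}

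\begin{corollary}\label{CorLW}
Fix $p>2$. In blocks of weight $w\ge2$, the decomposition numbers $[S^\mu:D^\lambda]$ with $\mu$ having at most three rows are bounded by $\exp(O((\log w)^2))$. In particular, the exponential growth predicted in \cite{LW} does not occur.
\end{corollary}
\begin{proof}
The $p$-core of $\mu$ has at most three rows, and hence size at most $6(p-1)$. So $n\le p(w+6)$, and Theorem~\ref{ThmSym} applies.
\end{proof}

\subsection{Growth rates of ideals}

For an ideal $I<\bk S_\infty$, set $I_n=I\cap\bk S_n$. In \cite{Co1}, the size of a T-prime ideal is measured by
$$\mathtt{g}(I)=\lim_{n\to\infty}\big(\dim\bk S_n/I_n\big)^{1/2n}.$$
In positive characteristic, such an ideal is not determined by its inductive system $\Phi(I)$, which consists of the simple modules of the algebras $\bk S_n/I_n$. For ideals containing the annihilator $\TAnn(V)$ of the tensor powers of $V$, its growth rate nevertheless is.

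\begin{corollary}
Let $p>2$ and let $I$ be a proper T-prime ideal containing $\TAnn(V)$. Then
$$\mathtt{g}(I)\;=\;\lim_{n\to\infty}\;\max_{D\in\Phi(I)^n}(\dim D)^{1/n}.$$
\end{corollary}
\begin{proof}
Let $d_n$ be the maximal dimension of a module in $\Phi(I)^n$. Clearly $d_n^2\le\dim\bk S_n/I_n$. As a bimodule, $\bk S_n/I_n$ is a subquotient of $\End_{\bk}(V^{\otimes n})$. Its composition factors are of the form $\Hom_{\bk}(D,D')$ with $D,D'\in\Phi(I)^n$. So Theorem~\ref{ThmSym} gives
$$\dim\bk S_n/I_n\;\le\;\big((n+1)^2\beta_p(n)\,d_n\big)^2,$$
and we conclude by taking $2n$-th roots.
\end{proof}

\begin{question}
Is $\dim T(\lambda)$ subexponential in $\lambda$ for every reductive group and every $p$? For $SL_3$ and fixed $p$, is it bounded by a polynomial?
\end{question}

\end{document}
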